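# Explicit exact designs: k-wise independent permutations and unitary designs with zero error

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N$ and every $2\le k\le N^{c}$, we construct a set of $N^{O(k)}$ permutations of $N$ points that is *exactly* $k$-wise independent. Each member can be evaluated in time $\mathrm{poly}(k,\log N)$. For $k\ge4$, the best previous explicit family had size exponential in $N$. The same method gives exact orthogonal and unitary $k$-designs on $n$ qubits that have $2^{O(nk)}$ elements, have polynomial-size circuits, and can be sampled efficiently. All these sizes are optimal up to the constant in the exponent.

## 1. Introduction

Let $G$ be $S_N$ (as permutation matrices), $O(N)$ or $U(N)$. Let $V_t$ be the space of functions on $G$ that are polynomials of degree at most $t$ in the entries of $g$ and $\bar g$. A distribution on $G$ has *strength $t$* if it gives every $f\in V_t$ its Haar mean $\int f$.

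For $S_N$, strength $k$ is exact $k$-wise independence: any $k$ distinct points are sent to a uniformly random tuple of $k$ distinct points. For $O(N)$ and $U(N)$, a distribution of strength $2k$ is an exact $k$-design, meaning that $\mathbb E\,[g^{\otimes k}\otimes\bar g^{\otimes k}]$ equals its Haar value.

### Previous work

**Approximate designs.** Strongly explicit $\varepsilon$-approximate designs of size $\mathrm{poly}(N^k/\varepsilon)$ are due to Kaplan, Naor and Reingold [KNR] and Kassabov [Kas] for $S_N$. O'Donnell, Servedio and Paredes [OSP] obtained them for $O(2^n)$ and $U(2^n)$. Constant spectral gaps are now also known [BH, ABHHT]. None of these results gives $\varepsilon=0$, a goal that [OSP] say "seems extremely difficult".

**Exact permutations.** Algebraic families exist for $k\le3$. An explicit construction for larger $k$ was posed as an open problem in [KNR].

- Kuperberg, Lovett and Peled [KLP] proved that sets of size $N^{O(k)}$ exist. Their proof gives no efficient algorithm, even a randomized one.
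- The best explicit sets, due to Finucane, Peled and Yaari [FPY], have size $k^{2N}$.
- Alon and Lovett [AL] showed that a good approximate family supports an exact non-uniform distribution. Its weights come from a linear program of size $N^{\Theta(k)}$.
- Harvey and Sahami [HS] achieved size $N^{O(k)}$ for the weaker requirement that the *relative order* of any $k$ images be uniform.

**Exact unitary designs.** The Clifford group is a 3-design [Web]. For general $k$, the circuits of Nakata et al. [N+] have exponential size. Du, Cheng and Ma [DCM] recently obtained exact designs with shallow circuits by reweighting approximate ones. Sampling their distribution takes exponential time, and they leave efficient sampling open.

### Results

Throughout, $c>0$ is a sufficiently small absolute constant.

**Theorem 1.** For all integers $N$ and $2\le k\le N^c$, there are distinct permutations $\pi_1,\dots,\pi_R\in S_N$, with $R\le N^{O(k)}$, whose uniform distribution is exactly $k$-wise independent. Given $N,k,s,x$, a deterministic algorithm computes $R$, $\pi_s(x)$ and $\pi_s^{-1}(x)$ in time $\mathrm{poly}(k,\log N)$.

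Let $\mathcal G$ consist of the gates NOT, CNOT, Toffoli, Hadamard and $\Gamma^{\pm1}$, where $\Gamma=\frac15\begin{pmatrix}3&-4\\4&3\end{pmatrix}$. In the unitary case, add $\mathrm{diag}(1,i)$. Circuits may use ancillas that start and end in $|0\rangle$.

**Theorem 2.** Let $N=2^n$, let $G$ be $O(N)$ or $U(N)$, and let $2\le k\le N^c$.

**(a)** There is an exact $k$-design supported on $N^{O(k)}$ circuits over $\mathcal G$, each of size $\mathrm{poly}(n,k)$. A classical algorithm samples it exactly, from fair coins, in expected time $\mathrm{poly}(n,k)$.

**(b)** There is an *equally weighted* exact $k$-design $(U_1,\dots,U_R)$ with $R\le N^{O(k)}$. Given $s$ and $\varepsilon$, a deterministic classical algorithm outputs a circuit implementing $U_s$ to precision $\varepsilon$, in time $\mathrm{poly}(n,k,\log(1/\varepsilon))$.

A distribution of strength $t$ has support of size at least $\dim V_{\lfloor t/2\rfloor}$, so size $N^{\Omega(k)}$ is necessary in both theorems. The next result shows that (a) and (b) cannot be merged.

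**Proposition 3.** Fix a finite gate set with algebraic entries. For large $k$ and all $n\ge n_1(k)$, every equally weighted exact $k$-design for $U(2^n)$ made of circuits over this gate set has $2^{\Omega(nk\log k)}$ elements.

The images of a fixed subset under Theorem 1 form a strongly explicit combinatorial $k$-design with $N^{O(k)}$ blocks, for any block size, with repeated blocks allowed. The first columns in Theorem 2 form exact spherical and state designs.

We do not treat $k>N^c$, and we do not optimize circuit depth.

### Method

We annihilate one band of degrees $(t/2,t]$ at a time. On such a band, a constant number of simple random rounds already has error $N^{-Ct}$, for any desired constant $C$. More importantly, this error is an average of terms that are *individually tiny and individually computable*.

A signed design and a reproducing kernel rewrite the error as an average of tiny multiples of differences $f(h\tau)-f(h)$. Here $\tau$ is a transposition or an elementary rotation. We sample one such term and cancel it by slightly biasing the decision to apply $\tau$. No large linear system is solved.

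## 2. Bands and estimators

In Sections 2–7, $t\le4k$ is a power of two, $d=2t$ and $L=4t$. If $G\ne S_N$, then $N=2^n$. "Efficient" means deterministic time $\mathrm{poly}(t,\log N)$. Since $2t\le N^{4c}$, each factor $(2t)^{O(t)}$ below is at most $N^{t/16}$ once $c$ is small. We obtain $t$-wise independent bit strings in the usual way, from random polynomials over a binary field.

### The band

Let $W=V_t\ominus V_{\lfloor t/2\rfloor}$, the orthogonal complement in $L^2(G)$. It is invariant under left and right translation, inversion and complex conjugation.

Let $K_j\in V_j$ represent evaluation at the identity on $V_j$, and put $K=K_t-K_{\lfloor t/2\rfloor}$. Then $K\in W$ is a real class function with $K(g^{-1})=K(g)$, and
$$f(h)=\int K(u^{-1}h)f(u)\,du\qquad(f\in W).\tag{1}$$

For $S_N$, let $\rho$ be the permutation representation on $t$-tuples of distinct points. Otherwise let $\rho(g)=\bigoplus_{a+b\le t}g^{\otimes a}\otimes\bar g^{\otimes b}$. In both cases $\dim\rho\le N^{O(t)}$, and the entries of $\rho$ span $V_t$.

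Define $Q=\int K(v)\rho(v)\,dv$. It commutes with $\rho(G)$. Since $K\perp V_{\lfloor t/2\rfloor}$, we have the following rule.

> **(Z)** If $\Phi$ intertwines $\rho$ with a representation whose entries lie in $V_{\lfloor t/2\rfloor}$, then $\Phi Q=0$.

### Estimators

An *estimator* for a quantity is an efficient algorithm that reads $O(t\log N)$ random bits and returns an element of $\mathbb Q(i)$ whose expectation is exactly that quantity. The quantity may depend on an input. The *height* of the estimator is the largest absolute value it returns.

When $G=S_N$, we also require all outputs to be rational, with an efficiently computable common denominator $N^{O(t)}$ that does not depend on the input.

A quantity is *tame* if it has an estimator of height $N^{O(t)}$. We use two rules.

- To estimate a product, use independent seeds. Heights multiply.
- To estimate a sum of $R\le N^{O(t)}$ efficiently indexed terms, pad the number of terms to a power of two and sample one. The height grows by a factor of at most $2R$.

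A *triple estimator* for a matrix $B$ returns $(x,y,\gamma)$ with $\mathbb E[\gamma\, e_ye_x^{\mathsf T}]=B$. A *column estimator* takes $x$ as input and returns $(y,\gamma)$ with $\mathbb E[\gamma e_y]=Be_x$. The conventions above apply to $\gamma$. Column estimators compose under matrix multiplication, and their heights multiply with no dimension factor.

## 3. Moves

A *move* is an element $\tau$ together with a subgroup $C\ni\tau$, of the following kind.

For $S_N$, the subgroup is $C=\{1,(a\,b)\}$ for a transposition $(a\,b)$.

For $O(N)$, let $\mathcal X$ be the Lie algebra basis $\{E_{ab}-E_{ba}:a<b\}$. For $U(N)$, add the matrices $i(E_{ab}+E_{ba})$ and $iE_{aa}$. Then $C=\{e^{\theta X}:\theta\in\mathbb R\}$ for some $X\in\mathcal X$, and $\tau=e^{\theta^*X}$ with $\theta^*$ in the finite set $\Theta$ defined next.

Let $\theta_0=2\arccos(3/5)$. The number $e^{i\theta_0}$ is algebraic and is not a root of unity. Baker's theorem [Bak, Thm. 3.1] therefore gives $\mathrm{dist}(j\theta_0,2\pi\mathbb Z)\ge(2j)^{-O(1)}$ for $j\geq1$. By pigeonhole, some $j=O(d^2)$ makes this distance at most $1/(6d^2)$. So the first $\mathrm{poly}(d)$ multiples of $j\theta_0$ form a set $\Theta\ni0$ that comes within $1/(6d^2)$ of every angle. Their sines and cosines are rational.

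Every move has a circuit of size $\mathrm{poly}(n,t)$ over $\mathcal G$. Indeed, reversible classical gates reduce a two-level rotation to a controlled one-qubit rotation. Controlled-$\Gamma^2$ equals $\Gamma\cdot\mathrm{CNOT}\cdot\Gamma^{-1}\cdot\mathrm{CNOT}$, with $\Gamma$ acting on the target. Conjugation by $\mathrm{diag}(1,i)$ handles $i(E_{ab}+E_{ba})$. For $iE_{aa}$, use as target an ancilla in an eigenstate $(|0\rangle\pm i|1\rangle)/\sqrt2$ of $\Gamma$.

For a move $(\tau,C)$ and a function $p$ on $C$, define
$$\Lambda_\eta(p)=\int_Cp\;-\;\eta\,\big(p(\tau)-p(1)\big).$$
For $S_N$ and $|\eta|\le\frac12$, this is a probability distribution on $C$. For circles we need the following lemma. "Degree" refers to trigonometric polynomials, and $\eta_0=1/(200t^2)$.

**Lemma 4.**

**(a)** One can efficiently find rationals $a_\theta$ with $\sum|a_\theta|\le2d$ such that $p'(0)=\sum_{\theta\in\Theta}a_\theta p(\theta)$ whenever $\deg p\le d$.

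**(b)** For rational $|\eta|\le\eta_0$, one can find in polynomial time a rational probability distribution on $\Theta$ that agrees with $\Lambda_\eta$ in degree at most $t$.

**(c)** Let $\nu=2t+2$. There are holomorphic functions $z_1,\dots,z_\nu$ on $|\eta|\le\eta_0$, bounded by 2, with the following property. For real $\eta$, the points $z_j(\eta)$ lie on the unit circle, and their uniform distribution agrees with $\Lambda_\eta$ in degree at most $t$. Their first $r$ Taylor coefficients can be computed to $b$ bits in time $\mathrm{poly}(t,r,b)$.

*Proof.* (a) Bernstein's inequality $\|p'\|_\infty\le d\|p\|_\infty$ gives $\|p\|_\infty\le2\max_\Theta|p|$. Hence $|p'(0)|\le2d\max_\Theta|p|$. By duality the weights exist, and a rational linear program finds them.

(b) Let $p$ be real and nonnegative on $\Theta$, with $\|p\|_\infty=1$. Bernstein's inequality gives $p\ge-1/(6d)$ everywhere, so $\max p=1$. A nonnegative trigonometric polynomial of degree at most $d$ is bounded by $2d+1$ times its mean. Applying this to $p+1/(6d)$ gives $\int p\ge1/(6d)\ge2|\eta|$. Thus $\Lambda_\eta(p)\ge0$. Farkas' lemma gives the weights, and linear programming finds them.

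(c) We use Chebyshev's method of prescribing power sums. Put $p_r=\nu\eta(1-e^{ir\theta^*})$, and define polynomials $e_r(\eta)$ by
$$\sum_{r=0}^te_rx^r\equiv\exp\Big(-\sum_{r=1}^tp_rx^r/r\Big)\pmod{x^{t+1}}.$$
Let $e_r^*$ be $e_r$ with conjugated coefficients, and set $P_\eta(z)=\sum_{r=0}^t(e_rz^{\nu-r}+e_r^*z^r)$. By Newton's identities, the first $t$ power sums of its roots are $p_1,\dots,p_t$. These are the required moments.

For complex $|\eta|\le\eta_0$, both $\sum_{r\ge1}|e_r|$ and $\sum_{r\ge1}|e_r^*|$ are at most $e^{1/25}-1<0.041$. For real $\eta$, the function $e^{-i(t+1)\theta}P_\eta(e^{i\theta})$ is real and lies within $0.082$ of $2\cos((t+1)\theta)$. It therefore changes sign $\nu$ times, so all roots lie on the unit circle.

Now take the disjoint discs of radius $1/\nu$ about the roots of $P_0=z^\nu+1$. On their boundaries, $|P_0|\ge3-e>0.28$ and $|P_\eta-P_0|\le2e\cdot0.041<0.23$. By Rouché's theorem each disc contains one simple root, which is holomorphic in $\eta$. Its Taylor coefficients are found by solving $P_\eta(z(\eta))=0$ order by order. ∎

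## 4. The kernel is tame

**Lemma 5.** There is a matrix $M$ with tame entries such that $K(g)=\mathrm{tr}(M\rho(g))$.

*Proof.* Consider the following class functions, each assigned weight $r\ge1$.

| $G$ | functions of weight $r$ | model distribution |
|---|---|---|
| $S_N$ | the number $c_r$ of $r$-cycles | Poisson with mean $1/r$ |
| $O(N)$ | $\mathrm{tr}\,g^r$ | normal with mean $\mathbf 1[r\text{ even}]$ and variance $r$ |
| $U(N)$ | $\mathrm{Re}\,\mathrm{tr}\,g^r$ and $\mathrm{Im}\,\mathrm{tr}\,g^r$ | normal with mean $0$ and variance $r/2$ |

Call these functions $y_v$. One of weight $r$ is an explicit combination of at most $2N^r$ monomials of degree $r$.

The class functions in $V_j$ are exactly the polynomials of weighted degree at most $j$ in the $y_v$. For $O(N)$ and $U(N)$, this holds because conjugation invariants are generated by traces of words in $g$ and $g^*$ [Pro].

For $S_N$, average a monomial over conjugation. The result is proportional to the number of injective homomorphisms from a digraph with at most $j$ edges into the graph of $g$. By Möbius inversion, this number is a combination of homomorphism counts of quotient digraphs. A connected digraph with $e$ edges has $\mathrm{tr}\,g^r$ homomorphisms, where $0\le r\le e$ is the gcd of the net lengths of its cycles. Finally, $\mathrm{tr}\,g^r=\sum_{s\mid r}sc_s$ for $r\ge1$.

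For $N\ge4t$, the joint moments of the $y_v$ of weighted degree at most $2t$ are *exactly* those of independent variables with the model distributions [DS, DE]. Let $p_{v,a}$ be the monic orthogonal polynomial of degree $a$ for the model distribution of $y_v$, a Charlier or Hermite polynomial. Products of these polynomials form an orthogonal basis of the class functions in $V_j$, for $j\le t$. Therefore
$$K_j(g)=\sum_{\mathrm{wt}(\alpha)\le j}\ \prod_v\frac{p_{v,\alpha_v}(y_v(1))\;p_{v,\alpha_v}(y_v(g))}{\|p_{v,\alpha_v}\|^2}.$$

Expanding gives $N^{O(t)}$ efficiently indexed monomials, with efficiently computable coefficients of size $N^{O(t)}$. For $O(N)$ and $U(N)$, each monomial is an entry of $\rho$. For $S_N$, each nonzero monomial is a sum of at most $N^t$ entries, obtained by extending its input tuple to length $t$.

It remains to check denominators for $S_N$. The Charlier polynomial of degree $a$ for $c_r$ has coefficients in $r^{-a}\mathbb Z$ and squared norm $a!\,r^{-a}$. Also, $rc_r$ has integer coefficients. So every denominator divides $\prod_r r^{3\alpha_r}\alpha_r!$, which divides $(t!)^3$. ∎

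## 5. A signed design

**Lemma 6.** An efficient algorithm turns $O(t\log N)$ random bits into a rational $w$ with $|w|\le N^{O(t)}$ and moves $(\tau_1,C_1),\dots,(\tau_L,C_L)$ such that
$$\mathbb E\big[w\,f(\tau_1\cdots\tau_L)\big]=\int f\qquad(f\in V_{d}).\tag{2}$$
For $S_N$, the denominator of $w$ divides $(N)_d=N(N-1)\cdots(N-d+1)$.

Shorter products are padded with identity moves.

*Proof for $S_N$.* Let $|\sigma|$ be $N$ minus the number of cycles of $\sigma$. Fix $d$-tuples $x,y$ of distinct points. The partial map $x\mapsto y$ splits the $N$ points into some number $\kappa$ of closed cycles and $N-d$ paths, counting isolated points as paths. Its extensions to a permutation correspond to permutations of these paths. Hence
$$\sum_{\sigma x=y}z^{|\sigma|}=z^{d-\kappa}Z(z),\qquad Z(z)=\prod_{i=0}^{N-d-1}(1+iz).$$

Divide by $Z(z)$ and add the coefficients of $z^0,\dots,z^d$. This gives
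$$\sum_{\sigma x=y,\ |\sigma|\le d}w_{|\sigma|}=1,\qquad\text{where } w_j=\sum_{i=0}^{d-j}[z^i]\,Z(z)^{-1}.$$
So the weights $w_{|\sigma|}/(N)_d$ integrate $V_d$ exactly.

The $w_j$ are integers of size at most $(d+1)N^{2d}$. They are efficiently computable from the power sums of $1,\dots,N-d-1$ by Newton's identities. Each $\sigma$ with $|\sigma|=j$ is uniquely a product $(a_1b_1)\cdots(a_jb_j)$ with $a_i<b_i$ and $b_1<\dots<b_j$. Now sample one of these $N^{O(t)}$ terms. ∎

*Proof for $O(N)$ and $U(N)$.* A monomial of degree less than $N$ misses some column. Flipping the sign of that column shows that the monomial has the same integral over $O(N)$ and $SO(N)$. So we may integrate over the connected group $G_0=SO(N)$ or $U(N)$.

*Step 1: reduce to a torus.* Let $Y_1,\dots,Y_r\in\mathcal X$ generate the standard maximal torus. For $f\in V_d$, write
$$\phi(\theta)=\int_{G_0}f\big(he^{\sum_j\theta_jY_j}h^{-1}\big)\,dh=\sum_{\|\lambda\|_1\le d}\hat\phi(\lambda)e^{i\lambda\cdot\theta}.$$
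Let $\delta$ be half the sum of the positive roots. Put $q(\lambda)=\mathrm{sgn}(v)$ if $\lambda=\delta-v\delta$ for some $v$ in the Weyl group, and $q(\lambda)=0$ otherwise. The Weyl character formula gives $\int f=\sum_\lambda q(\lambda)\hat\phi(\lambda)$.

The Weyl group consists of permutations or signed permutations. So $q(\lambda)$ is efficiently computable when $\lambda$ has $O(d)$ nonzero entries.

*Step 2: pass to derivatives at the identity.* List the integers as $\xi_0,\xi_1,\ldots=0,1,-1,2,-2,\ldots$. For $a\in\mathbb N^r$, put $\xi_a=(\xi_{a_j})_j$. Every integer vector $\lambda$ with $\|\lambda\|_1\le d$ equals $\xi_a$ for some $|a|\le L$. At these points, $q$ agrees with its Newton interpolant
$$\tilde q(\lambda)=\sum_{|a|\le L}\sum_{b\le a}q(\xi_b)\prod_j\frac{\prod_{s<a_j}(\lambda_j-\xi_s)}{\prod_{s\le a_j,\ s\ne b_j}(\xi_{b_j}-\xi_s)}.$$
This polynomial has degree at most $L$ and tame coefficients. Moreover, $\int f=\tilde q(-i\partial)\phi(0)$.

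Define the multilinear form
$$\mathcal D(X_1,\dots,X_l)=\partial_{s_1}\cdots\partial_{s_l}f(e^{s_1X_1}\cdots e^{s_lX_l})\big|_{s=0}.$$
The $Y_j$ commute, so
$$\partial_{j_1}\cdots\partial_{j_l}\phi(0)=\int\mathcal D(hY_{j_1}h^{-1},\dots,hY_{j_l}h^{-1})\,dh.$$
Expand each $hY_jh^{-1}$ in the basis $\mathcal X$. Its coordinates are explicit quadratics in $h$ and $\bar h$. This writes $\int f$ as a combination of the values $\mathcal D(X_1,\dots,X_l)$ with $X_i\in\mathcal X$ and $l\le L$. The coefficients are tame provided that Haar moments of degree at most $2L$ are tame.

*Step 3: Haar moments are tame.* By the Weingarten formulas [CS, CM], a moment of degree $2l$ is an explicit sum of at most $((2l)!)^2$ values of
$$\frac1{l!}\sum_{\lambda\vdash l}\frac{\chi^\lambda(1)\chi^\lambda(\sigma)}{\prod_{(a,b)\in\lambda}(N+b-a)}\qquad\text{or}\qquad\frac1{(2l)!}\sum_{\lambda\vdash l}\ \sum_{\zeta\in S_2\wr S_l}\frac{\chi^{2\lambda}(1)\chi^{2\lambda}(\sigma\zeta)}{\prod_{(a,b)\in\lambda}(N+2b-a-1)}.$$
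These formulas are for $U(N)$ and $O(N)$ respectively, and $\chi$ denotes symmetric group characters. By Frobenius' formula, a character value of $S_j$ is a coefficient of a Vandermonde determinant times a product of power sums. It is thus a sum of at most $j!\,j^j$ efficiently computable terms in $\{0,\pm1\}$. So the moments are tame.

*Step 4: return to group elements.* The function $f(e^{s_1X_1}\cdots e^{s_lX_l})$ has degree at most $d$ in each $s_i$. Replace each derivative by the rule of Lemma 4(a). This expresses $\int f$ as a combination of $N^{O(t)}$ values $f(\tau_1\cdots\tau_L)$, with tame coefficients that do not depend on $f$.

Sample a term and estimate its coefficient. Taking the real part of the weight preserves (2), because $V_d$ is spanned by real functions. ∎

A product of $L$ moves acts on at most $2L$ coordinates, so its entries under $\rho$ are efficiently computable. The entries of $K\rho$ lie in $V_{2t}$. Lemmas 5 and 6 therefore show that **the entries of $Q$ are tame.**

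## 6. Mixing on a band, with an estimable error

**Lemma 7.** There is a random $g_0\in G$, generated from $O(t\log N)$ bits, such that $A=\mathbb E\rho(g_0)$ satisfies
$$AQ=TQ$$
for a matrix $T$ that has a column estimator of height at most $N^{-t/16}$. For $S_N$, the maps $g_0^{\pm1}$ can be evaluated efficiently. Otherwise, $g_0$ has an efficiently constructible circuit over $\mathcal G$.

It suffices to achieve height $(2t)^{O(t)}N^{-t/8}$.

We call tensor positions *legs*. For set partitions of the legs, write $\omega\le\pi$ if $\omega$ refines $\pi$, and let $\mu$ be the Möbius function. There are at most $t^t$ partitions, and $|\mu|\le t!$. For any function $\psi$ on partitions,
$$\psi(\kappa)=\sum_{\omega\le\pi}\mu(\omega,\pi)\,\psi(\omega)\,\mathbf 1[\pi\le\kappa].\tag{3}$$

### 6.1 Orthogonal and unitary groups

As in [NHKW], we alternate diagonal and Hadamard layers. Let $g_0=DHD'H$, where $H$ is the $n$-qubit Hadamard transform. The matrices $D,D'$ are independent and diagonal. Each has $t$-wise independent entries, uniform in $\{\pm1\}$ for $O(N)$ and in $\{\pm1,\pm i\}$ for $U(N)$.

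Work in one summand of $\rho$, with $s\le t$ legs. Call a set of legs *neutral* if its number of $g$-legs minus its number of $\bar g$-legs is divisible by 2 (for $O(N)$) or by 4 (for $U(N)$). Neutral sets have even size.

The diagonal entry of $\mathbb E\rho(D)$ at $x$ is 1 if every class of equal coordinates of $x$ is neutral, and 0 otherwise. By (3), $\mathbb E\rho(D)$ is a combination of projectors $\Delta_\pi$, where every block of $\pi$ is neutral. Here $\Delta_\pi$ projects onto the tuples that are constant on the blocks of $\pi$.

So $A$ is a combination of $(2t)^{O(t)}$ terms
$$\Delta_\pi\,\rho(H)\Delta_{\pi'}\rho(H),$$
with coefficients of size $(2t)^{O(t)}$.

Let $\mathcal C_\pi\le\mathbb F_2^s$ be spanned by the indicators of the blocks of $\pi$. Regard a tuple as an element of $(\mathbb F_2^s)^n$. Then $\Delta_\pi$ restricts to $\mathcal C_\pi^{\,n}$, and $\rho(H)\Delta_{\pi'}\rho(H)$ averages over translations by $(\mathcal C_{\pi'}^\perp)^n$.

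Each nonzero column of our term is therefore uniform on an explicit affine subspace. Its total mass is $N^{-e}$, where $e$ is the dimension of the image of $\mathcal C_{\pi'}^\perp$ in $\mathbb F_2^s/\mathcal C_\pi$. Sampling that subspace gives a column estimator of height $N^{-e}$.

Call a two-element block shared by $\pi$ and $\pi'$ a *common pair*. Let $s'$ be the number of legs outside the common pairs.

*Case $s'\le t/2$.* On a common pair, the term acts by $e_a\otimes e_b\mapsto\mathbf 1[a=b]\,N^{-1}\sum_ze_z\otimes e_z$. The pair is neutral, so the contraction $e_a\otimes e_b\mapsto\mathbf 1[a=b]$ is equivariant. The term thus factors through an intertwiner onto $s'$ legs. By (Z), it annihilates $Q$.

*Case $s'>t/2$.* On the $s'$ remaining legs, choose a perfect matching that refines $\pi'$ and contains no block of $\pi$. This is possible for two reasons. A remaining two-element block of $\pi'$ is not a block of $\pi$. A complete graph of even order at least 4 still has a perfect matching after any matching is deleted.

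The indicators of the matched pairs span a subspace of $\mathcal C_{\pi'}^\perp$ of dimension $s'/2$. A sum of them lies in $\mathcal C_\pi$ only if its support is a union of blocks of the join of $\pi$ with the matching. Each such block has at least four legs. Hence $e\ge s'/2-s'/4>t/8$.

Let $T$ be the sum of the terms in the second case, with their coefficients. ∎

### 6.2 Permutations

Here $g_0$ is a spreading step followed by a grid step. This layout resembles the Feistel construction of Naor and Reingold [NR]. Let $A_{\rm sp}$ and $A_{\rm gr}$ be the means of $\rho$ for the two independent steps. We prove two claims.

**(i)** The entries of $A_{\rm sp}$ have an estimator of height $(2t)^{O(t)}N^{-t}$.

**(ii)** $A_{\rm gr}Q=BQ$, where $B$ has a triple estimator of height $(2t)^{O(t)}N^{7t/8}$.

These imply the lemma. Since $Q$ commutes with $A_{\rm sp}$, we may take $T=BA_{\rm sp}$. On input $x$, draw $(x',y,\gamma)$ for $B$. Output $y$, with weight $\gamma$ times an estimate of $(A_{\rm sp})_{x'x}$.

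**The spreading step.** Let $N_0=2^{n_0}$ satisfy $N/2<N_0\le N$. The butterfly network on $\{0,1\}^{n_0}$ has $n_0$ layers. In layer $l$, each pair of strings that differ only in bit $l$ has a switch, whose bit says whether to swap the pair.

The route from an input to an output is unique. So the event that $j\le t$ distinct inputs reach prescribed outputs is either impossible or prescribes an efficiently computable set of $\ell\le jn_0$ switch bits. In the latter case,
$$2^{-\ell}\le j!\,N_0^{-j}.\tag{4}$$
To see this, suppose the first layer sends $j_0$ and $j_1$ routes into the two sub-networks. At most $\min(j_0,j_1)$ first-layer switches are shared by two routes, and $2^{\min(j_0,j_1)}\le\binom j{j_0}$. Induction gives $2^{jn_0-\ell}\le j!$.

We draw the switch bits from a small-bias space in the style of [AGHP], chosen so that its biases can be computed exactly. Name the switches by distinct elements $v$ of a binary field of size $N^{O(1)}$. Let $p_v\in\mathbb F_2[X]$ have as its coefficient string the binary expansion of $(1,v,\dots,v^{tn_0-1})$. By the Vandermonde determinant, any $tn_0$ of these polynomials are linearly independent. Their degrees are below some $d_0=\mathrm{poly}(t,\log N)$.

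Choose $r=O(t\log N)$ with $2^r\ge d_0N_0^t$, and draw $\alpha,\beta\in\mathbb F_{2^r}$ uniformly. Give switch $v$ the bit $\langle\beta,p_v(\alpha)\rangle$.

Let $U$ be a nonempty set of at most $tn_0$ switches, and put $p_U=\sum_{v\in U}p_v\ne0$. The parity of the bits in $U$ has bias
$$b(U)=\Pr[p_U(\alpha)=0]=2^{-r}\deg\gcd\big(p_U,\,X^{2^r}-X\big)\le N_0^{-t}.$$
This is efficiently computable by repeated squaring.

An event that prescribes $\ell$ bits has probability $2^{-\ell}\big(1+\sum_{U\ne\emptyset}\pm b(U)\big)$, with known signs. Sample $U$ uniformly among the $2^\ell$ subsets. By (4), this gives an estimator of height at most $2^{-\ell}+N_0^{-t}\le2\,j!\,N_0^{-j}$. Its denominator is a power of two of size $N^{O(t)}$.

The spreading step applies one such network to the set $I_1$ of the first $N_0$ points. It then applies an independent one to the set $I_2$ of the last $N_0$ points. These two sets cover all the points.

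Fix tuples $x$ and $y$. Put $j_1=\#\{i:x_i\in I_1\}$ and $j_2=\#\{i:y_i\in I_2\}$. If some $i$ has $x_i\notin I_1$ and $y_i\notin I_2$, the transition probability is zero.

Otherwise, sum over the intermediate tuple $z$. We must have $z_i=x_i$ when $x_i\notin I_1$, and $z_i=y_i$ when $y_i\notin I_2$. The other $j_1+j_2-t$ coordinates lie in $I_1\cap I_2$. Sampling them uniformly from $I_1$ gives height at most
$$N_0^{\,j_1+j_2-t}\cdot2\,t!\,N_0^{-j_1}\cdot2\,t!\,N_0^{-j_2}=4(t!)^2N_0^{-t}.$$
This proves (i).

**The grid step.** Let $q=\lfloor\sqrt N\rfloor$. The *rows* are consecutive intervals of length $q$, except that the last has length in $[q,2q)$. The *columns* are the residue classes modulo $q$.

Cyclically shift every row, and then cyclically shift every column. Each shift amount is uniform in $\{0,\dots,2N_0-1\}$. The row shifts are $t$-wise independent, as are the column shifts, and the two families are independent.

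Let $P$ be the transition matrix of one point, and let $J$ be the all-ones matrix. On a line of length $\ell$, each cyclic shift has probability $1/\ell+O(1/N)$. An ordinary row meets each column once, and the last row meets it at most twice. Therefore
$$P=J/N+E_1+E_2.\tag{5}$$
Here $E_1$ has entries $O(N^{-3/2})$. The matrix $E_2$ has entries $O(1/N)$ and is supported on the $O(N^{3/2})$ positions whose input lies in the last row. So $E_1$ and $E_2$ have triple estimators of height $O(\sqrt N)$, and $J/N$ has one of height $O(N)$. Each uses $O(\log N)$ bits.

For now, act on all of $[N]^t$. Let $\Delta_\pi$ project onto the tuples in which each block of $\pi$ lies within one row. Let $R_\omega$ be the averaging operator that draws one independent shift amount for each block of $\omega$ and moves each leg of that block, within its own row, by that amount. Define $\Delta'_{\pi'}$ and $R'_{\omega'}$ in the same way for columns.

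The operators $\Delta_\pi$ and $R_\omega$ commute. By (3), the mean of the grid step is
$$\sum_{\omega\le\pi}\ \sum_{\omega'\le\pi'}\mu(\omega,\pi)\mu(\omega',\pi')\;R'_{\omega'}\Delta'_{\pi'}\Delta_\pi R_\omega .$$

Fix a term. Let $S$ be the set of legs in non-singleton blocks of $\pi$ or $\pi'$. The term is the tensor product of an operator on the legs in $S$ with a copy of $P$ on every other leg. Expand each copy of $P$ by (5). This gives $(2t)^{O(t)}$ terms in all. In each of them, let $j$ be the number of legs that do not carry $J/N$. Restrict input and output to tuples of distinct points, so that the terms add up to $A_{\rm gr}$.

*Case $j\le t/2$.* The column at $x$ depends on only $j$ coordinates of $x$. The term factors through the equivariant map that forgets the other coordinates. By (Z), it annihilates $Q$.

*Case $j>t/2$.* Write the operator on $S$ as a sum over the middle tuples $z\in[N]^S$ allowed by $\Delta'_{\pi'}\Delta_\pi$. Join two legs if they share a block of $\pi$ or $\pi'$. This graph on $S$ has no isolated vertex, so it has at most $|S|/2$ components.

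In a spanning forest, each root has $N$ possible values. Every other leg has $O(\sqrt N)$ possible values given its parent. So the allowed $z$ lie in an efficiently indexed set of size $2^{O(t)}N^{3|S|/4}$.

Sample $z$ from this set, giving it weight zero if it is not allowed, and sample the shift amounts. Undo the row shifts to get the input, and apply the column shifts to get the output. Combined with the estimators on the other legs, this is a triple estimator of height
$$2^{O(t)}\,N^{3|S|/4}\,N^{(j-|S|)/2}\,N^{t-j}\le2^{O(t)}N^{t-j/4}\le2^{O(t)}N^{7t/8}.$$
All denominators divide $(4N_0^2N)^t$. Let $B$ be the sum of the terms in this case, with their coefficients. This proves (ii), and with it Lemma 7. ∎

## 7. Cancelling the error

Let $m$ be a large absolute constant. Draw the following independently:

- $g$, a product of $m$ independent copies of $g_0$;
- $w$ and the moves $(\tau_1,C_1),\dots,(\tau_L,C_L)$ from Lemma 6;
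- an index $l$, uniform in $\{1,\dots,L\}$.

Write $\sigma_j=\tau_1\cdots\tau_j$, with $\sigma_0=1$, and put $\sigma=\sigma_L$.

**Proposition 8.** Using $O(t\log N)$ further random bits, one can efficiently compute indices $x,y$ and a number $\gamma$ with $|\gamma|\le N^{-10}$ such that the following holds. Put
$$\eta=\mathrm{Re}\big(\gamma\,\rho((g\sigma)^{-1})_{xy}\big).$$
Given all the previous choices, let $\zeta\in C_l$ have any distribution that agrees with $\Lambda_\eta$, for the move $(\tau_l,C_l)$, in degree at most $t$. Then
$$\mathbb E\,f(g\,\sigma_{l-1}\,\zeta)=0\qquad\text{for every }f\in W.$$

*Proof.* Let $b=\sigma_{l-1}\zeta_0$, where $\zeta_0$ is Haar distributed on $C_l$. Define the deterministic function
$$F(u)=\mathbb E\,K(u^{-1}gb).$$
It is real and lies in $W$, so $\int F=0$. By (1), the uncorrected error is
$$\mathbb Ef(gb)=\int Ff\qquad(f\in W).\tag{6}$$

*Estimating $F$.* The matrix $Q$ commutes with $A$, and $AQ=TQ$. Hence $A^{j+1}Q=TQA^j=TA^jQ$, and so $A^mQ=T^mQ$. Also, (1) gives $K(h)=\mathrm{tr}(M\rho(h)Q)$. Writing $A'=\mathbb E\rho(b)$, we obtain
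$$F(u)=\mathrm{tr}\big(\rho(u^{-1})\;T^mQA'M\big).$$

The entries of $Q$ and $M$ are tame. So are those of $A'$: sample the moves and $l$, and average over $\zeta_0$ exactly. On a circle, this means taking the constant term of an explicit trigonometric polynomial of degree at most $t$. The entries of $T^m$ have an estimator of height $N^{-mt/16}$.

Summing over a constant number of indices, we get a random triple $(x,y,\gamma_0)$ such that
$$\mathbb E\big[\gamma_0\,\rho(u^{-1})_{xy}\big]=F(u)\ \text{ for all }u,\qquad|\gamma_0|\le N^{C_0t-mt/16}.$$
The constant $C_0$ does not depend on $m$, and neither does the bound on $w$. Draw this triple with fresh bits and set $\gamma=Lw\gamma_0$. For a large enough constant $m$, we have $|\gamma|\le N^{-10}$.

*Exactness.* Averaged over the fresh bits, $\eta$ equals $Lw\,F(g\sigma)$. For $f\in W$, the definition of $\Lambda_\eta$ and (6) give
$$\begin{aligned}
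\mathbb Ef(g\sigma_{l-1}\zeta)&=\int Ff-\mathbb E\Big[Lw\,F(g\sigma)\big(f(g\sigma_l)-f(g\sigma_{l-1})\big)\Big]\\
&=\int Ff-\mathbb E\Big[w\,F(g\sigma)\big(f(g\sigma)-f(g)\big)\Big].
\end{aligned}$$
The second line follows by averaging over $l$ and telescoping.

For fixed $g$, the function $u\mapsto F(gu)\big(f(gu)-f(g)\big)$ lies in $V_{2t}$. By (2), the last expectation, conditioned on $g$, equals $\int Ff-f(g)\int F=\int Ff$. The two terms cancel. ∎

Since $\rho$ is unitary, we always have $|\eta|\le N^{-10}$.

## 8. Proofs of the main results

Let $h_t=g\sigma_{l-1}\zeta$ be the random element of Proposition 8. Take independent $h_1,h_2,h_4,\dots,h_{t^*}$. Here $t^*$ is the least power of two that is at least $k$ for $S_N$, or at least $2k$ for the other groups.

Each band is invariant under translation on both sides. Conditioning on all factors except $h_t$ shows that the product $h_1h_2h_4\cdots h_{t^*}$ gives mean zero to band $t$. The bands and the constants span $V_{t^*}$, so the product has strength $t^*$. The seed lengths add up to $\sum_tO(t\log N)=O(k\log N)$.

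It remains to implement the choice of $\zeta$.

### Proof of Theorem 1

For $S_N$, the entry $\rho((g\sigma)^{-1})_{xy}$ is found by evaluating $g\sigma$ at $t$ points. So $\eta$ is efficiently computable, and it has a fixed denominator $D_t\le N^{O(t)}$. One more uniform integer in $\{1,\dots,2D_t\}$ samples $\zeta$ exactly from $\Lambda_\eta$.

This gives a strongly explicit, exactly $k$-wise independent list $u_1,\dots,u_{R_0}$, with $R_0\le N^{O(k)}$. We now remove repetitions.

Let $p=\lceil\log_2R_0\rceil+k\lceil\log_2N\rceil$, so that $2p\le N$. For $v\in\mathbb F_2^p$, put $\epsilon_v=\prod_{i=1}^p(2i-1\ \ 2i)^{v_i}$. Let $\mathcal C\le\mathbb F_2^p$ be the usual linear space of $k$-wise independent bits, of dimension at most $k\lceil\log_2N\rceil$. It has at least $R_0$ cosets. By linear algebra, assign to the indices $s$ vectors $v_s$ in distinct cosets.

Let $\hat u_s$ be the unique permutation of the form $u_s\epsilon_v$ that satisfies $\hat u_s(2i-1)<\hat u_s(2i)$ for all $i\le p$. It is found with $2p$ evaluations. The final family is
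$$\{\hat u_s\,\epsilon_{v_s+z}\ :\ s\le R_0,\ z\in\mathcal C\}.$$

A member determines $v_s+z$ through the order of its values on the $p$ pairs. It therefore determines $s$ and $z$, so the members are distinct.

A fixed $k$-tuple meets at most $k$ of the pairs. Its image under the family is thus distributed like its image under $u_s\epsilon_v$, with $s$ and $v$ uniform and independent. That image is uniform. ∎

### Proof of Theorem 2(a)

The number $\eta$ depends on at most $t$ entries of $g\sigma$. The fast Walsh–Hadamard transform computes them exactly in time $N\cdot\mathrm{poly}(n,t)$. They lie in $\mathbb Q(i)$, because the Hadamard layers come in pairs.

Now use the identity
$$\Lambda_\eta=(1-1/N)\,\Lambda_0+(1/N)\,\Lambda_{N\eta},$$
noting that $|N\eta|\le\eta_0$. With probability $1-1/N$, sample from the distribution of Lemma 4(b) for $\Lambda_0$, without computing $\eta$. Otherwise, compute $\eta$ and sample from the distribution for $\Lambda_{N\eta}$.

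The expected time is $\mathrm{poly}(n,t)$. The element $\zeta$ is one of $\mathrm{poly}(t)$ moves. So the product has $N^{O(k)}$ possible values, each a circuit of size $\mathrm{poly}(n,k)$ over $\mathcal G$. ∎

### Proof of Theorem 2(b)

Choose $\zeta$ uniformly among the $2t+2$ points of Lemma 4(c). This defines an equally weighted exact design of size $N^{O(k)}$.

To implement $\zeta$ without computing $\eta$ classically, we let the circuit supply the amplitudes. Let $\Pi_0,\Pi_\pm$ be the eigenprojectors of the generator of $C_l$, for the eigenvalues $0,\pm i$. Write the chosen point as $z_j(\eta)=\sum_ra_r\eta^r$. Then $|a_0|=1$, and Cauchy's estimate gives $|a_r|\le2\eta_0^{-r}$. We have
$$\zeta=\big(\Pi_0+a_0\Pi_++\bar a_0\Pi_-\big)+\sum_{r\ge1}\eta^r\big(a_r\Pi_++\bar a_r\Pi_-\big).\tag{7}$$

An operator has a *block encoding of weight $\lambda$* if it equals $\lambda\langle0|\mathcal U|0\rangle$ for a circuit $\mathcal U$ with ancillas. Weights multiply under products and add under sums, at polynomial cost in circuit size [GSLW].

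The first bracket in (7) is an explicit unitary, and $\Pi_\pm$ have weight 1. The scalar $\rho((g\sigma)^{-1})_{xy}$ and its conjugate are products of amplitudes of known circuits. So $\eta$ has weight $|\gamma|\le N^{-10}$.

Truncate (7) after $O(\log(k/\varepsilon))$ terms. The truncation error is as small a multiple of $\varepsilon/k$ as we wish. The weight is at most $1+4\sum_{r\ge1}(|\gamma|/\eta_0)^r\le2$, and we pad it to exactly 2.

One round of robust oblivious amplitude amplification [BCCKS] turns a weight-2 encoding of an operator within $\delta$ of a unitary into an implementation of that unitary with error $O(\delta)$. Apply it to each of the $O(\log k)$ elements $\zeta$, and compile the numerical one-qubit gates by Solovay–Kitaev. All of this takes time $\mathrm{poly}(n,k,\log(1/\varepsilon))$. ∎

### Proof of Proposition 3

Choose an integer $D\ge1$ such that $D$ times any gate entry is an algebraic integer. Suppose the design has $R$ elements.

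Let $\Delta_a(U)$ be the leading $a\times a$ minor. Then $\Delta_a^b$ is the matrix coefficient of a unit highest weight vector, for the $a\times b$ rectangle. Schur orthogonality and the hook-content formula give
$$\int|\Delta_a|^{2b}=\frac{\prod\text{hook lengths}}{\prod_{i\le a,\ j\le b}(N+j-i)}.$$
If $ab\le k$, the numerator divides $k!$. Also, $R$ times this rational number is a sum of values $|\Delta_a(U)|^{2b}$, so it lies in $\mathbb Z[1/D]$.

For an integer $j\in[\sqrt k,k/2]$, take $a=a_j=\lfloor k/(2j)\rfloor$ and $b=j+a_j$. Then $ab\le k$, and $N+j$ occurs $a_j$ times in the denominator. Let $N_j$ be the largest divisor of $N+j$ that is coprime to $D$. It follows that $N_j^{a_j}$ divides $k!\,R$.

The numbers $N+j$ have pairwise gcds at most $k$. In particular, for each prime $p\mid D$, at most one of them is divisible by a power of $p$ exceeding $k$. So $N_j\ge N/k^{O_D(1)}$ for all but $O_D(1)$ values of $j$.

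Taking the least common multiple of the $N_j^{a_j}$ gives
$$R\ \ge\ c_{k,D}\,N^{\sum_ja_j-O_D(\sqrt k)}\ \ge\ c_{k,D}\,N^{\frac14k\ln k-O_D(k)},$$
where $c_{k,D}>0$ does not depend on $N$. ∎
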